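\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calt}{\mathcal{T}}

\title{A hyperbolic Kan--Thurston theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each simplicial complex $X$ we associate, functorially, a cube
complex $T_X$ whose vertex links are flag-no-square, together with an
involution $\tau$ and a map $T_X\to X$. Both $T_X$ and the fixed set
of $\tau$ have the homology of $X$, and the quotient by $\tau$ has the
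homotopy type of $X$. When $X$ is finite-dimensional, $T_X$ is locally
CAT($-1$). This answers a question of Leary. Our bounds on the
dimension of $T_X$ are sharp.

In particular, every finite connected complex has the homology of a
torsion-free, virtually special hyperbolic group, and there are acyclic
hyperbolic groups of arbitrarily large cohomological dimension. We also
show that, for each $k$, every simplicial complex has the homology of a
$k$-large simplicial complex of the same dimension.
\end{abstract}

\maketitle

\section{Introduction}

Kan and Thurston proved that any simplicial complex $X$ receives a map
from an aspherical space that is an isomorphism on homology for all
local coefficients on $X$~\cite{KT}. Baumslag, Dyer and Heller showed
that the aspherical space can be finite when $X$ is~\cite{BDH}, Maunder
gave a short proof~\cite{Maunder}, and Hausmann showed that its
fundamental group can be a duality group~\cite{Hausmann}. Leary found a
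metric version~\cite[Theorem~A]{Leary}, in which the space is a locally
CAT(0) cubical complex carrying an involution whose quotient is homotopy
equivalent to $X$. Kim combined the results of Hausmann and
Leary~\cite{Kim}.

Leary's construction, like that of~\cite{BDH}, increases dimension by
taking direct products, so the groups that it produces contain $\zz^2$.
He asked whether his theorem holds with CAT($-1$) in place of CAT(0),
and, as a first step, whether there are high-dimensional locally
CAT($-1$) spaces that are acyclic but not contractible; see
\cite[Q~1.23]{Bestvina} and the closing remarks of~\cite{Leary}.

There are several partial results. Negatively curved acyclic
2-complexes appear in~\cite{Leary}; see also~\cite{PW}. Januszkiewicz
and \'Swi\c{a}tkowski showed that each finite complex is homotopy
equivalent to the quotient of a CAT($-1$) complex by a proper cocompact
action~\cite[Theorem~20.2]{JS}, but their groups have torsion. Strict
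hyperbolization~\cite{CD} gives locally CAT($-1$) spaces whose homology
surjects onto that of $X$, in general with a large kernel. The
constructions of high-dimensional hyperbolic groups in
\cite{Haglund,JS,Osajda} pass to finite covers whose homology is not
controlled. Our purpose is to answer both of Leary's questions
affirmatively.

We recall the link conditions involved. A simplicial complex is
\emph{$k$-large} if it is flag and no cycle of length $\ell$ with
$4\le \ell<k$ is a full subcomplex~\cite{JS}. A 5-large complex is also
called \emph{flag-no-square}. Gromov observed that a cube complex with
flag links is locally CAT(0), and that a finite cube complex with
flag-no-square links becomes locally CAT($-1$) when its cubes are
replaced by small hyperbolic cubes~\cite[4.2.C]{Gromov}.

\begin{theoremA}
For each simplicial complex $X$ there are a cube complex $T_X$ with
flag-no-square vertex links, a cubical involution $\tau$ of $T_X$, and
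a map $t_X\colon T_X\to X$ such that the following hold.
\begin{enumerate}
\item For every local coefficient system on $X$, the map $t_X$ is a
homology isomorphism.
\item The map $t_X$ factors through a homotopy equivalence
$T_X/\tau\to X$.
\item For every local coefficient system on $X$, the restriction of
$t_X$ to the fixed set $T_X^\tau$ is a homology isomorphism.
\item For each $n$ there is $\epsilon>0$ such that, whenever
$\dim X\le n$, giving each cube the metric of a regular hyperbolic cube
of edge length $\epsilon$ makes $T_X$ locally CAT($-1$).
\end{enumerate}
The complex $T_X$ is finite whenever $X$ is. We have
$\dim T_X^\tau=\dim X$. We also have $\dim T_X=\dim X$ unless
$\dim X=2$, in which case $\dim T_X\le 3$.

The triple $(T_X,\tau,t_X)$ is natural for simplicial maps $f$ that are
injective on simplices, and $T$ preserves unions of subcomplexes. If $f$
is injective then so is $T_f$. If $f$ is locally injective then $T_f$ is
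a local isometry, both for the Euclidean metrics and for the metrics
in~(4).
\end{theoremA}

The cubes of $T_X$ are embedded, but two of them may meet in more than
one face. The second cubical subdivision is a cubical complex in the
strict sense~\cite[Appendix~C]{Leary}, so Theorem~A contains the main
theorem of~\cite{Leary}. The exception in dimension two is unavoidable
(Proposition~\ref{prop:sharp}). Without the involution there is no
exception, and the link condition can be made as strong as one likes.

\begin{theoremB}
Let $k\ge5$ and let $X$ be a simplicial complex. There is a $k$-large
simplicial complex $D_X$ with $\dim D_X=\dim X$, finite if $X$ is, and a
map $D_X\to X$ that is a homology isomorphism for every local
coefficient system on $X$. The same holds with $D_X$ a cube complex whose
vertex links are $k$-large.
\end{theoremB}

As in \cite{Maunder,Leary}, we replace the simplices of $X$ by acyclic
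complexes. The difficulty is to embed a negatively curved homology
$(n-1)$-sphere $B$ in a negatively curved acyclic $n$-complex. We do
this by a counting argument. First we make $B$ null-homologous in a
negatively curved complex $W$, which has a great deal of unwanted
homology, carried by an $(n-1)$-dimensional spine. Next we glue many
copies of $W$ together, so that nearly every cell of the spine is shared
by a very large number of copies. The result still contains one
null-homologous copy of $B$ for each copy of $W$, but the rank of its
homology is small by comparison. After a modification, this homology has
a basis represented by spheres of the same kind as $B$. We kill the basis
elements by identifying them with some of the null-homologous spheres,
and there are spheres left over.

The patterns in which the copies are glued are the finite $k$-large
complexes of Januszkiewicz and \'Swi\c{a}tkowski, in the form given
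in~\cite{ABJLMS}. Our isolated subcomplexes are a variant of the
strongly convex subcomplexes of~\cite{JS}. Attaching along them by
arbitrary maps is a combinatorial analogue of relative
hyperbolization~\cite{DJW}. The idea that small pieces of a pattern are
tree-like is also central to Otto's work on hypergraph
covers~\cite{Otto}.

Section~\ref{sec:large} sets up the gluing lemma and states the
embedding theorem, Theorem~\ref{thm:fill}, whose proof occupies
Sections~\ref{sec:prisms}--\ref{sec:acyclic}.
Section~\ref{sec:inv} constructs the involution, and
Section~\ref{sec:main} proves Theorems A and~B.
Section~\ref{sec:other} gives some consequences, and
Section~\ref{sec:closing} records what remains open.

\section{Large complexes and isolated subcomplexes}\label{sec:large}

Fix $k\ge5$. We treat two cases together. In the \emph{simplicial case},
$K$ is an $n$-simplex, its \emph{colours} are its vertices, and
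`complex' means simplicial complex. In the \emph{cubical case},
$K=[0,1]^n$, its colours are the coordinate directions, and `complex'
means cube complex.

A complex \emph{over $K$} is a complex with a map to $K$, the
\emph{folding}, that takes each cell isomorphically to a face of $K$.
Maps between complexes over $K$ are combinatorial and commute with the
foldings. They need not be injective, but they are injective on each
cell. Until Section~\ref{sec:main} all complexes are finite. Base
vertices are denoted by $o$, homology has integer coefficients, and
distance means edge-path distance.

\begin{definition}
A simplicial complex is \emph{large} if it is $k$-large. A subcomplex
$Y$ of a simplicial complex $Z$ is \emph{isolated} if it is full and,
for each connected set $S$ of at most $k$ vertices outside $Y$, the
vertices of $Y$ that have a neighbour in $S$ span a simplex (possibly
empty).

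A cube complex is \emph{large} if its vertex links are large simplicial
complexes. A subcomplex $Y$ of a cube complex $Z$ is \emph{isolated} if
$\Lk_Y(v)$ is isolated in $\Lk_Z(v)$ for each vertex $v$ of $Y$.
\end{definition}

For large simplicial complexes, both conditions are preserved by passing
to the link of a simplex of $Y$ and by joining with a simplex. In both
cases a single vertex is isolated, a wedge of isolated pairs is an
isolated pair, and each summand of a wedge is isolated in it.

\begin{lemma}\label{lem:glue}
\begin{enumerate}
\item If $Y$ is isolated in $Y'$ and $Y'$ is isolated in $Z$, then $Y$
is isolated in $Z$.
\item Let $Y$ be isolated in a large complex $Z$, and let
$f\colon Y\to Z'$ be any map to a large complex. Then $Z'\cup_f Z$ is a
large complex in which $Z'$ is isolated.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the simplicial case first. For (1), let $S$ be a connected set
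of at most $k$ vertices outside $Y$. If $S$ misses $Y'$ there is nothing
to prove. Otherwise, the neighbours in $Y'$ of each component of
$S\setminus Y'$ span a simplex. Hence $S\cap Y'$ is connected and has
the same neighbours in $Y$ as $S$, and these span a simplex.

For (2), let $S$ be a connected set of at most $k$ vertices of
$Z\setminus Y$, and let $\sigma$ be the simplex spanned by its
neighbours in $Y$. The map $f$ is injective on $\sigma$. Taking $S$ to
be a single vertex shows that $Z'\cup_fZ$ is simplicial. In general, the
full subcomplex on $S\cup f(\sigma)$ is isomorphic to the full
subcomplex of $Z$ on $S\cup\sigma$. Thus $Z'$ is isolated. A clique
containing a vertex $z\notin Z'$ lifts to a clique in $Z$, as one sees
by taking $S=\{z,z'\}$ for each of its other vertices $z'\notin Z'$. So
$Z'\cup_fZ$ is flag.

A full cycle of length $\ell$, where $4\le\ell<k$, would have vertices
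both inside and outside $Z'$. Let $S$ be a component of the part outside
$Z'$. The neighbours of $S$ on the cycle are equal or adjacent, so the
cycle lies in $S\cup f(\sigma)$. This contradicts the largeness of $Z$.

In the cubical case, apply the simplicial case to links. The link of a
vertex $v$ of $Z'$ in $Z'\cup_fZ$ is obtained from $\Lk_{Z'}(v)$ by
gluing on $\Lk_Z(y)$ along $\Lk_Y(y)$ for each $y\in f^{-1}(v)$.
\end{proof}

We call the passage from $Z'$ to $Z'\cup_fZ$ an \emph{attachment}; the
case $Y=\emptyset$ is allowed. If a complex is obtained from a large
complex $Z'$ by a sequence of attachments, then it is large and $Z'$ is
isolated in it.

\begin{theorem}\label{thm:fill}
In either case, let $Y$ be a large complex over $K$ with
$\dim Y<n=\dim K$. Then $Y$ is an isolated subcomplex of a large acyclic
complex $\widehat Y$ over $K$ such that
\begin{enumerate}
\item[(a)] each $(n-1)$-cell of $Y$ is a face of exactly one $n$-cell of
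$\widehat Y$;
\item[(b)] $\pi_1(\widehat Y)$ is normally generated by the images of
finitely many maps from large acyclic complexes, each lying over a face
of $K$ of dimension at most two.
\end{enumerate}
\end{theorem}

For $n=0$ take a point. For $n=1$ join each vertex of $Y$ to a new
vertex by a path of length at least $k$ and of the appropriate parity.
In Sections~\ref{sec:prisms}--\ref{sec:acyclic} we suppose that $n\ge2$
and that the theorem is known, in both cases, in dimensions less
than~$n$.

\section{Prisms and collars}\label{sec:prisms}

Order the colours of $K$. For a proper face $F$ of $K$, let $F^+$ be the
face spanned by $F$ and the first colour that $F$ does not use. Note
that $F'\subseteq F$ implies $(F')^+\subseteq F^+$.

We define complexes $B(F)\subseteq\Pi(F)$ over $F^+$ by induction on
$\dim F$. To form $B(F)$, start with two disjoint copies $F_0$ and $F_1$
of $F$. For each proper face $F'$ of $F$, in order of increasing
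dimension, attach $\Pi(F')$ along $B(F')$, identifying $F'_i$ with the
corresponding face of $F_i$. Then $B(F)$ is large and has the same
dimension as $F$. The \emph{prism} $\Pi(F)$ is a complex
$\widehat{B(F)}$ satisfying the conclusions of Theorem~\ref{thm:fill}
over $F^+$. Thus prisms exist when $\dim F\le n-2$, and $B(F)$ is
defined for every proper face. Our task is to construct $\Pi(F)$ when
$F$ is a facet of $K$.

Let $Y$ be a complex over $K$, not necessarily large, such that prisms
exist for the images of all its cells. Define $\Cone(Y)$ by starting
with $Y\sqcup K$ and, for each cell $\sigma$ of $Y$ in order of
increasing dimension, gluing on a copy of $\Pi(F)$ along $B(F)$. Here
$F$ is the image of $\sigma$, the cell $F_0$ is identified with
$\sigma$, and $F_1$ is identified with $F\subseteq K$.

If $Y\to Z$ is a map to a large complex, then $Z\cup_Y\Cone(Y)$ is
obtained from $Z$ by attachments. We say that it is obtained by
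\emph{coning off} $Y$.

A \emph{good sphere} is an $(n-1)$-dimensional complex over $K$ that has
the homology of $S^{n-1}$ and has a \emph{unit cell}, that is, a cell
with coefficient $\pm1$ in a generating cycle.

\begin{lemma}\label{lem:cone}
The complex $\Cone(Y)$ is acyclic, and its fundamental group is normally
generated by the images of the fundamental groups of its prisms. If $F$
is a facet, then $B(F)$ is a good sphere with unit cell $F_0$.
\end{lemma}

\begin{proof}
Let $B^-(F)$ be $B(F)$ with the open cell $F_0$ removed. It is built
from $F_1$ by gluing on the acyclic complexes $\Pi(F')$ along
$B^-(F')$, so it is acyclic by induction. This proves the last claim.
Similarly, $\Cone(Y)$ is built from $K$ by gluing on prisms $\Pi(F)$
along $B^-(F)$. The other claims follow from the Mayer--Vietoris and van
Kampen theorems.
\end{proof}

In particular, once prisms exist for the facets, we may take
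$\widehat Y=\Cone(Y)$ in Theorem~\ref{thm:fill}. Properties (a) and~(b)
are inherited from the prisms.

The next lemma pushes a subcomplex off itself without changing its
homology. It is the reason why the cubical case needs the simplicial
one.

\begin{lemma}\label{lem:collar}
Let $Y$ be a connected subcomplex of a large complex $Z$ over $K$, with
$\dim Y<n$. There is a complex $Z\cup N$, obtained from $Z$ by
attachments, with $Z\cap N=Y$, and a subcomplex $Y'\subseteq N$ disjoint
from $Y$, with $\dim Y'<n$, such that the following hold.
\begin{enumerate}
\item The inclusion $Y\to N$ is a homotopy equivalence. The inclusion
$Y'\to N$ is a homology isomorphism and is surjective on $\pi_1$.
\item Each vertex of $N$ lies in $Y$ or $Y'$, and each vertex of $Y$ has
a neighbour in~$Y'$.
\item Each $(n-1)$-cell of $Y$ is a face of exactly one $n$-cell of $N$.
\item If $Y$ is a good sphere then so is $Y'$.
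\end{enumerate}
\end{lemma}

\begin{proof}
A cell $\sigma$ of $Y$ omits $n-\dim\sigma$ colours. Let $K_\sigma$ be
the simplex with these colours as vertices; its dimension is
$n-1-\dim\sigma<n$. By descending induction on $\dim\sigma$ we define
large acyclic \emph{simplicial} complexes $A_\sigma$ over $K_\sigma$.
Let $\partial A_\sigma$ be the union of the $A_{\sigma'}$ for
$\sigma'\supsetneq\sigma$. It is built by attaching each $A_{\sigma'}$
along $\partial A_{\sigma'}$, so it is large, and its dimension is less
than that of $K_\sigma$. Put $A_\sigma=\widehat{\partial A_\sigma}$. If
$\dim\sigma=n-1$ then $A_\sigma$ is a point.

In the simplicial case, attach $\sigma*A_\sigma$ along
$\sigma*\partial A_\sigma$ for each $\sigma$, in order of decreasing
dimension. Put $N=\bigcup\sigma*A_\sigma$ and $Y'=\bigcup A_\sigma$.

In the cubical case, for a simplicial complex $A$ with vertex set $V$,
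let $\square A\subseteq[0,1]^V$ be the union of the origin and the cubes
$[0,1]^\alpha$ for $\alpha\in A$. The faces that miss the origin form a
subcomplex $\square'A$ homeomorphic to $A$, and $\square A$ is the cone
on it. Attach $\sigma\times\square A_\sigma$ along
$\sigma\times\square\,\partial A_\sigma$, again in order of decreasing
dimension, with $\sigma$ identified with $\sigma\times\{0\}$. This is an
attachment, because each vertex link in $\sigma\times\square A_\sigma$
is the join of a simplex with $\Lk_{A_\sigma}(\alpha)$ for some possibly
empty simplex $\alpha$, and likewise for $\partial A_\sigma$. The
colouring of $A_\sigma$ extends the folding. Put
$N=\bigcup\sigma\times\square A_\sigma$ and
$Y'=\bigcup\sigma\times\square'A_\sigma$.

In both cases $N$ is built from $Y$ by gluing on contractible complexes
along contractible subcomplexes. Taking the cells in order of increasing
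dimension instead, $N$ is built from $Y'$ by gluing on contractible
complexes along subcomplexes homeomorphic to the acyclic joins
$\partial\sigma*A_\sigma$. This proves (1). Parts (2) and~(3) are
immediate.

For (4), let $z$ and $z'$ be generating cycles for $Y$ and $Y'$, let $c$
be an $n$-chain in $N$ with $\partial c=z-z'$, and let $t$ be a unit
cell of $Y$. In the cubical case, $t\times[0,1]$ is the only $n$-cell
containing $t$ and the only one containing $t\times\{1\}$. So
$t\times\{1\}$ is a unit cell of $Y'$.

In the simplicial case, choose faces
$t=\sigma_0\supset\sigma_1\supset\dots\supset\sigma_{n-1}$ with
$\dim\sigma_i=n-1-i$. Let $\alpha_0$ be the point $A_t$. Using
property~(a), let $\alpha_i$ be the unique $i$-simplex of $A_{\sigma_i}$
containing $\alpha_{i-1}$. For dimension reasons $\alpha_i$ is not in
$\partial A_{\sigma_i}$, so it lies in $A_\sigma$ only if
$\sigma\subseteq\sigma_i$. Hence, for $1\le i\le n-1$, the only
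$n$-simplices containing $\sigma_i*\alpha_{i-1}$ are
$\sigma_{i-1}*\alpha_{i-1}$ and $\sigma_i*\alpha_i$. Also $t$ lies only
in $\sigma_0*\alpha_0$, and $\alpha_{n-1}$ lies only in
$\sigma_{n-1}*\alpha_{n-1}$. So each $\sigma_i*\alpha_i$ has coefficient
$\pm1$ in $c$, and $\alpha_{n-1}$ is a unit cell of $Y'$.
\end{proof}

\begin{definition}
Let $Y$ be a connected, pointed, isolated subcomplex of a large complex
$W$ over $K$. A \emph{spine} for $(W,Y)$ is a connected subcomplex
$\Sigma$ of dimension less than $n$ such that $\Sigma\cap Y=\{o\}$,
$H_*(W,\Sigma)=0$ and, if $n\ge3$, the map $\pi_1(\Sigma)\to\pi_1(W)$ is
surjective. A cell is \emph{near} if it has a vertex at distance at most
$k$ from $Y$.
\end{definition}

Suppose that $Y$ is large, connected and pointed, with $\dim Y<n$. Apply
Lemma~\ref{lem:collar} with $Z=Y$, then to $Y'$, and so on, $k+1$ times
in all. Call the result the \emph{long collar} $E$ of $Y$, and let $Y^*$
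be the last of the subcomplexes $Y',Y'',\dots$. Then $Y^*$ is at
distance $k+1$ from $Y$, and there is a path $p$ of length $k+1$ from
$o$ to $Y^*$. The complex $p\cup Y^*$ is a spine for $(E,Y)$, and its
near cells are $k+1$ vertices and $k+1$ edges of $p$.

\section{Gluing many copies of a complex}\label{sec:patterns}

We use the following result from~\cite[Section~3]{ABJLMS}, where $P$ is
the development of a retra-product of cyclic groups of order $q$. It
refines~\cite[Section~19]{JS}.

\begin{theorem}\label{thm:pattern}
Let $\Lambda$ be a non-empty finite set, $q$ a prime, and $l\ge6$. There
is a finite $l$-large simplicial complex $P$ on which a finite $q$-group
$Q$ acts, with a simplex with vertex set $\Lambda$ as a strict
fundamental domain. This simplex has trivial stabilizer, and each of its
codimension one faces has stabilizer of order $q$.
\end{theorem}

Call the translates of the fundamental simplex \emph{chambers}. Each
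simplex of $P$ has a \emph{type}, which is a subset of $\Lambda$. Each
codimension one face of a chamber lies in exactly $q$ chambers.

When $q=2$, the chambers can be given signs so that any two with a
common codimension one face have opposite signs. Indeed, let $s_\lambda$
be the involution fixing the face of the fundamental chamber opposite
$\lambda$. It moves the vertex $\lambda$, which all the other $s_\mu$
fix. So the $s_\lambda$ are an irredundant generating set for a 2-group.
By Burnside's basis theorem this group has a homomorphism to $\{\pm1\}$
sending every $s_\lambda$ to $-1$, and we use it to assign signs on each
coset in $Q$.

Let $W$ be a large complex over $K$ and let
$(t_\lambda)_{\lambda\in\Lambda}$ be closed cells of $W$, which we call
\emph{mirrors}. For a cell $x$ of $W$ put
$c(x)=\{\lambda: x\not\subseteq t_\lambda\}$. Choose $P$ as above with
$l\ge k|\Lambda|$, and take a copy $W_g$ of $W$ for each chamber $g$.
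Define $U$ by identifying the copies of $x$ in $W_g$ and $W_h$ whenever
$g$ and $h$ have the same face of type $c(x)$. Thus the cells of $U$ are
the pairs $(x,\phi)$, where $\phi$ is a possibly empty simplex of $P$ of
type $c(x)$.

\begin{lemma}\label{lem:pattern}
The complex $U$ is large. If $Y$ is isolated in $W$ and every mirror is
at distance greater than $k$ from $Y$, then the copies $Y_g$ of $Y$ are
disjoint and their union is isolated in $U$.
\end{lemma}

\begin{proof}
In the simplicial case, $c(x)$ is the union of the sets $c(v)$ over the
vertices $v$ of $x$. So $U$ is simplicial, and vertices $(v_i,\phi_i)$
span a simplex if and only if the $v_i$ span a simplex of $W$ and the
$\phi_i$ span a simplex of $P$. Hence $U$ is flag.

Suppose that vertices $(v_i,\phi_i)$ form a full cycle of length $\ell$
with $4\le\ell<k$. If every two of the $\phi_i$ span a simplex, then the
$v_i$ form a full cycle in $W$, which is impossible. So assume that
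$\phi_i$ and $\phi_j$ do not span a simplex.

The full subcomplex of $P$ spanned by all the $\phi_a$ has fewer than
$l$ vertices, so its 1-skeleton is a chordal graph. Its maximal
simplices are therefore the vertices of a tree $\calt$ in which those
containing any given simplex span a subtree~\cite{Gavril}. Let $\calt_a$
be the subtree for $\phi_a$. Consecutive subtrees around the cycle
intersect, while $\calt_i$ and $\calt_j$ are disjoint. Choose an edge
$e$ of $\calt$ separating $\calt_i$ from $\calt_j$. Each of the two arcs
of the cycle between $i$ and $j$ has an interior index whose subtree
contains $e$. Call these indices $a$ and $b$; they are distinct and not
consecutive.

The two ends of $e$ are distinct maximal simplices, so their
intersection $\psi$ is not a chamber, and its type omits some $\lambda$.
Since $\phi_a,\phi_b\subseteq\psi$, both $v_a$ and $v_b$ lie in the
simplex $t_\lambda$. Hence $(v_a,\phi_a)$ and $(v_b,\phi_b)$ are equal
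or adjacent, which is a contradiction.

In the cubical case, the link of a vertex $(v,\phi)$ is obtained by the
simplicial construction from $\Lk_W(v)$, the mirrors
$\Lk_{t_\lambda}(v)$ for $\lambda\notin c(v)$, and the complex
$\Lk_P(\phi)$. The argument above applies to it, even if some of these
mirrors are empty.

For the last claim, no identifications are made within distance $k$
of~$Y$.
\end{proof}

The next lemma supplies the count on which the paper depends. Write
$Y^\nu$ for the wedge of $\nu$ copies of $Y$.

\begin{lemma}\label{lem:dense}
Let $\Sigma$ be a spine for $(W,Y)$ having $c_j$ near $j$-cells. For
some $\nu\ge1$ there is a large complex $V$ containing $Y^\nu$ as an
isolated subcomplex, and a spine $G$ for $(V,Y^\nu)$ that has at most
$(c_j+1)\nu$ cells of dimension $j$, for each~$j$. The complex $V$ is
obtained from $\nu$ copies of $W$ by identifying cells of the copies
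of~$\Sigma$.
\end{lemma}

\begin{proof}
Take as mirrors all the cells of $\Sigma$ that are not near; if there
are none, take $V=W$. Let $q$ be a prime larger than the number of cells
of $\Sigma$, and let $\nu$ be the number of chambers. Form $U$, and
obtain $V$ by identifying the base vertices of the $Y_g$. This amounts
to attaching $U$ to $Y^\nu$ along $\bigsqcup Y_g$, so $V$ is large and
$Y^\nu$ is isolated.

Let $G$ be the image of the copies of $\Sigma$. Then $V$ is obtained
from $G$ by gluing on $\nu$ copies of $W$ along $\Sigma$, so $G$ is a
spine. Each near cell of $\Sigma$ contributes at most $\nu$ cells
to~$G$. For any other cell $x$ of $\Sigma$ we have $c(x)\ne\Lambda$, so
$x$ contributes at most $\nu/q$ cells.
\end{proof}

\section{Acyclic complexes}\label{sec:acyclic}

\begin{lemma}\label{lem:null}
Let $B$ be a large pointed good sphere. There is a large complex $W$
containing $B$ as an isolated subcomplex, with $H_{n-1}(B)\to
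H_{n-1}(W)$ zero, and a spine for $(W,B)$ whose near cells all have
dimension at most one. Each $(n-1)$-cell of $B$ lies in exactly one
$n$-cell of $W$.
\end{lemma}

\begin{proof}
Let $E\supseteq p\cup B^*$ be the long collar of $B$. Let $b$ and $z$ be
homologous generating cycles for $B$ and $B^*$, and let $t$ be a unit
cell of $B^*$. Form $U$ from $E$, with $q=2$ and with the $(n-1)$-cells
of $B^*$ as mirrors. A subscript $g$ will denote the copy belonging to
the chamber $g$.

Each copy of a mirror is shared by exactly two chambers, and these have
opposite signs. Hence $\sum_g\mathrm{sign}(g)z_g=0$. In particular the
copies $t_1,\dots,t_m$ of $t$ divide the chambers into pairs
$\{g_i,h_i\}$, with $g_i$ positive and $h_i$ negative.

Define $W$ by identifying $B_{h_i}$ with $B_{g_{i+1}}$ for $i<m$, and
gluing $B_{h_m}$ to a copy of $K$ by the folding. Identify $B$ with
$B_{g_1}$. Thus $W$ is obtained by attaching $U$, along
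$\bigsqcup B_g$, to the disjoint union $Y_0$ of $K$ and $m$ copies
of~$B$. So $W$ is large and $B$ is isolated in it. It is connected, and
in $H_{n-1}(W)$ we have
\[
0=\sum_{i=1}^m\bigl([b_{g_i}]-[b_{h_i}]\bigr)=[b_{g_1}]-[b_{h_m}]
 =[b_{g_1}].
\]

Let $\Sigma_1$ be the image in $W$ of all the copies of $p\cup B^*$, and
let $\Sigma$ be $\Sigma_1$ with the open cells $t_1,\dots,t_m$ removed.
Since $H_*(E,p\cup B^*)=0$, the relative Mayer--Vietoris sequence
identifies $H_*(W,\Sigma_1)$ with the kernel, shifted up by one degree,
of the surjection
\[
\bigoplus_g H_*(B_g,o_g)\longrightarrow
H_*(Y_0,\text{base vertices}).
\]
So $H_*(W,\Sigma_1)$ is free and concentrated in degree $n$. It has a
basis whose boundaries in $\Sigma_1$ are the cycles
\[
z_{h_1}-z_{g_2},\quad\dots,\quad z_{h_{m-1}}-z_{g_m},\quad z_{h_m}.
\]
The group $H_*(\Sigma_1,\Sigma)$ is free on $t_1,\dots,t_m$ in degree
$n-1$. The cycles $z_{g_i}$ and $z_{h_i}$ involve $t_i$ with coefficient
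$\pm1$, and involve no other $t_j$. Therefore the boundary map
$H_n(W,\Sigma_1)\to H_{n-1}(\Sigma_1,\Sigma)$ is triangular with unit
diagonal, and $H_*(W,\Sigma)=0$.

By van Kampen's theorem $\pi_1(\Sigma_1)\to\pi_1(W)$ is surjective, since
$p\cup B^*$ is $\pi_1$-surjective in $E$ and the $B_g$ are connected. If
$n\ge3$ then $\pi_1(\Sigma)\to\pi_1(\Sigma_1)$ is surjective too. So
$\Sigma$ is a spine, and its near cells lie in $p_{g_1}$. The last claim
follows from Lemma~\ref{lem:collar}(3).
\end{proof}

\begin{lemma}\label{lem:wedge}
Let $Y$ be a wedge of finitely many large good spheres. There is a large
complex $W$ containing $Y$ as an isolated subcomplex, with
$H_{n-1}(Y)\to H_{n-1}(W)$ zero, and a spine for $(W,Y)$ that has at most
$k+1$ near $(n-1)$-cells. Each $(n-1)$-cell of $Y$ lies in exactly one
$n$-cell of $W$.
\end{lemma}

\begin{proof}
If $n\ge3$, take the wedge of the complexes given by
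Lemma~\ref{lem:null}. Its spine has no near $(n-1)$-cells.

If $n=2$, let $E\supseteq p\cup Y^*$ be the long collar of $Y$. Choose
closed paths $C_i\to Y^*$, based at the end of $p$, that represent a
basis of $H_1(Y^*)$. By inserting backtracks we may assume that each
cycle $C_i$ has at least $k$ edges, so that it is a large good sphere.
Let $W_i\supseteq C_i$ and $\Sigma_i$ be given by Lemma~\ref{lem:null},
and form $W$ by attaching each $W_i$ to $E$ along $C_i$. Then
$H_1(E)\to H_1(W)$ is zero. Put $\Sigma=p\cup\bigvee\Sigma_i$. Since
$H_*(\bigvee C_i,o)\to H_*(E,p)$ is an isomorphism and
$H_*(W_i,\Sigma_i)=0$, we have $H_*(W,\Sigma)=0$. The near edges of
$\Sigma$ are those of $p$.
\end{proof}

Next we explain how to glue a complex to itself. Let $Z$ be a large
connected pointed complex, and let $Y_1\vee Y_2$ be an isolated
subcomplex, where $Y_1$ and $Y_2$ are connected and meet at $o$. Let
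$f\colon Y_1\to Z$ be a pointed map with
\[
f(Y_1)\cap(Y_1\vee Y_2)=\{o\}.
\]
For a positive integer $M$ define
\[
\overline Z=(Z\times\zz/M)\big/\bigl((y,i)\sim(f(y),i+1)
\text{ for } y\in Y_1\bigr).
\]
All the copies of $o$ become a single vertex.

\begin{lemma}\label{lem:close}
If $M$ is sufficiently large, then $\overline Z$ is large and
$Y_2\times\{0\}$ is isolated in it. The group $\pi_1(\overline Z)$ is
generated by the images of the copies of $\pi_1(Z)$. If, on reduced
homology, the inclusion $Y_1\to Z$ is zero and $f$ is an isomorphism,
then $\overline Z$ is acyclic.
\end{lemma}

\begin{proof}
Consider first a finite chain of consecutive copies of $Z$, glued in the
same way but not closed up. It is built from the last copy by attaching
the others one at a time along $Y_1$, so it is large. Each copy of $Y_2$
is isolated in the chain. To see this, regard the corresponding copy of
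$Z$ as attached along $Y_1\vee Y_2$ to the wedge of $Y_2$ with the later
part of the chain, and apply Lemma~\ref{lem:glue}.

Each vertex of $\overline Z$ other than $o$ has a unique representative
$(z,i)$ with $z\notin Y_1$; call $i$ its level. The vertices other than
$o$ in any one cell have equal or consecutive levels. The part of
$\overline Z$ spanned by $o$ and the vertices in an interval of levels
that is short compared with $M$ is isomorphic to the corresponding part
of a chain.

In the simplicial case, a failure of one of the required conditions
would be witnessed by a clique, or by a set of at most $k+2$ vertices
that is connected once $o$ is deleted. Such a witness occupies a short
interval of levels, so it cannot exist. In the cubical case the same
reasoning applies to the link of $o$, where an edge at $o$ is given the
level of its other end. Every other link already occurs in a chain.

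The claim about $\pi_1$ holds because $Y_1$ is connected and $f$ fixes
$o$. Finally there is a short exact sequence of cellular chain complexes
\[
0\to\bigoplus_{\zz/M}C_*(Y_1,o)\to\bigoplus_{\zz/M}C_*(Z,o)\to
C_*(\overline Z,o)\to0,
\]
in which the first map is $(y,i)\mapsto(y,i)-(f(y),i+1)$. Under the
stated hypotheses this map is a homology isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
It remains to construct $\Pi(F)$ for the facets $F$ of $K$. Fix a vertex
$o$ of $K$. For each facet $F$, take a path in the prism $\Pi(o)$ from
$o_0$ to $o_1$, followed by a path in $K$ from $o$ to a vertex of $F$.
Let $B^\flat(F)$ be $B(F)$ with an arc, folded in the same way as this
path, glued on at the corresponding vertex of $F_1$. It is a large good
sphere, and we take the free end of the arc as its base vertex.

Let $Y$ be the wedge of $k+3$ copies of $B^\flat(F)$ for every facet
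$F$. Apply Lemma~\ref{lem:wedge} and then Lemma~\ref{lem:dense}. We
obtain a large complex $V$ in which $Y^\nu$ is isolated and
null-homologous, and a spine $G$ with at most $(k+2)\nu$ cells of
dimension $n-1$. Cone off the $(n-2)$-skeleton of $G$, which needs only
the prisms that we already have:
\[
Z=V\cup\Cone(G^{(n-2)}),\qquad G^+=G\cup\Cone(G^{(n-2)}).
\]
Then $H_*(Z,G^+)=0$, and $G^+$ is obtained from an acyclic complex by
adding the $(n-1)$-cells of $G$. So $\widetilde H_*(Z)$ is concentrated
in degree $n-1$, where it is free on these cells.

Let $\sigma$ be one of these cells, lying over the facet $F$. The cell
$\sigma$, the prisms on its proper faces, the prism on $o$ and the copy
of $K$ give a pointed map $f_\sigma\colon B^\flat(F)\to G^+$. It sends
the generating cycle to the basis element $\pm\sigma$.

Now $Y^\nu$ contains $(k+3)\nu$ copies of each $B^\flat(F)$, and there
are at most $(k+2)\nu$ cells $\sigma$. So we can assign to the cells
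$\sigma$ distinct summands of $Y^\nu$ of the appropriate kinds, with a
copy of every $B^\flat(F)$ left over. Let $Y_1$ be the wedge of the
assigned summands and $Y_2$ the wedge of the rest. The maps $f_\sigma$
combine to give a homology isomorphism $f\colon Y_1\to Z$. Its image
lies in $G^+$, which meets $Y^\nu$ only in $o$. By
Lemma~\ref{lem:close}, $\overline Z$ is a large acyclic complex over $K$
in which each $B(F)$ is isolated. Put $\Pi(F)=\overline Z$.

Property (a) holds because no step after Lemma~\ref{lem:wedge} glues
anything to an $(n-1)$-cell of $Y_2$. If $n=2$, property~(b) is
witnessed by the identity map. If $n\ge3$, the maps
\[
\pi_1(\Cone(G^{(n-2)}))\to\pi_1(G^+)\to\pi_1(Z)
\]
are surjective. So $\pi_1(\overline Z)$ is normally generated by images
of lower-dimensional prisms, and (b) follows by induction.
\end{proof}

\section{Contractible quotients}\label{sec:inv}

In this section we are in the cubical case, with $k=5$ and $K=[0,1]^3$.
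A \emph{$\tau$-complex} is a complex over $K$ with an involution $\tau$
that commutes with the folding. Its fixed set is a subcomplex, and the
other cells are permuted freely. For a pointed complex $A$, we write
$A\vee\tau A$ for the wedge of two copies of $A$ exchanged by $\tau$.

\begin{proposition}\label{prop:inv}
Let $A_0$ be a large acyclic pointed complex lying over a square face of
$K$. There is a large acyclic $\tau$-complex $L$, containing
$A_0\vee\tau A_0$ as an isolated subcomplex, such that $L^\tau$ is a
tree and $L/\tau$ is contractible.
\end{proposition}

The proof repeats the counting argument, with fundamental groups in
place of homology. Let $o$ be the image in $K$ of the base vertex of
$A_0$. Fix prisms for all the proper faces of $K$, and maps
$A\to\Pi(F)$ as in property~(b). To each such $A$ glue an arc that
follows a path in $\Pi(o)\cup K\cup\Pi(F)$ from $o_0$ to the image of a
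vertex of $A$, and take the free end as base vertex. Let $\cala$ be the
finite family consisting of these pointed complexes and $A_0$.

The members of $\cala$ are large, acyclic and of dimension at most two.
Their fundamental groups are normally generated by closed paths lying
over square faces. Call a pointed map from a member of $\cala$ a
\emph{marking}. By Lemma~\ref{lem:cone} there is a constant $c$ with the
following property.
\begin{itemize}
\item[$(*)$] If $Y$ has dimension at most two, has $s$ cells and has a
base vertex lying over $o$, then $\pi_1(\Cone(Y))$ is normally generated
by the images of at most $cs$ markings.
\end{itemize}

\begin{lemma}\label{lem:omega}
For each $A\in\cala$ there is a large acyclic $\tau$-complex $\Omega$,
containing $A\vee\tau A$ as an isolated subcomplex, such that
$\Omega^\tau$ is a tree, the map $\pi_1(A)\to\pi_1(\Omega/\tau)$ is
trivial, and $\pi_1(\Omega/\tau)$ is normally generated by the images of
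finitely many markings into $\Omega$.
\end{lemma}

\begin{proof}
Choose finitely many closed paths $C\to A$, each lying over a square
face, that normally generate $\pi_1(A)$. Extend each to a pointed map
$C^\flat\to A$, where $C^\flat$ is $C$ with an arc glued on. For each
$C$ we build a $\tau$-complex that kills it in the quotient.

Fold the annulus $C\times[0,1]$ into $K$ using the third direction. Fill
in $C\times\{1\}$ with a van Kampen diagram over the opposite square
face. The result is a square complex over $K$ that is a disc with
boundary $C$. Now replace each square by the other five faces of a cube
built on it, again folded using the third direction. This doubles the
number of squares at each old vertex, and each new vertex lies in three
squares. After doing this three times we have a disc $\Delta$ over $K$
with boundary $C$, in which each interior vertex lies in at least three
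squares and each original vertex lies in at least eight.

Let $R$ be the double cover of $\Delta$ branched over all the interior
vertices, omitting one original interior vertex if necessary to make
their number even. Let $\tau$ be the covering involution. The boundary
of $R$ is $C\sqcup\tau C$. Interior links of $R$ are cycles of length at
least six, and boundary links are arcs of length at least eight. So $R$
is large and its boundary is isolated.

Add a fixed base vertex $o$. Join it to $C$ and $\tau C$ by arcs so as
to form $C^\flat\vee\tau C^\flat$, and join it to each branch vertex by
a fixed arc over $K$. Call the result $R_1$; its fixed set is a tree.
The disc $\Delta$ collapses onto a maximal tree of its 1-skeleton, and
the collapses lift to $R$. So $R_1$ retracts equivariantly onto a
connected graph on which $\tau$ acts freely outside a tree. Hence
$\pi_1(R_1)$ has a free basis of closed paths $\gamma_j,\tau\gamma_j$,
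and the $\gamma_j$ generate $\pi_1(R_1/\tau)$.

Cone off each $\gamma_j$ and each $\tau\gamma_j$ separately, to obtain a
large acyclic $\tau$-complex $R_2$. In it $C^\flat\vee\tau C^\flat$ is
isolated. The loop $C$ bounds the disc $\Delta$ in $R_2/\tau$, and by
$(*)$ the group $\pi_1(R_2/\tau)$ is normally generated by finitely many
markings.

Form $Z$ by attaching all the complexes $R_2$ to $A\vee\tau A$ along the
$C^\flat\vee\tau C^\flat$. Form $Z_1$ by gluing them to $A$ along the
$C^\flat$ only. There is a natural map $u\colon Z_1\to Z$. Since $A$ and
the $R_2$ are acyclic, the Mayer--Vietoris sequence shows that
\[
u\vee\tau u\colon Z_1\vee Z_1\longrightarrow Z
\]
is a homology isomorphism. The only 3-cells of $Z_1$ are the copies of
$K$ in the cones on closed paths, and their square faces are free. So
$Z_1$ collapses to a 2-complex $Z_2$ containing $o$.

Define $\Omega$ by coning off $u|_{Z_2}$ and $\tau u|_{Z_2}$. Then
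$\Omega$ is large and acyclic, and its fixed set is a wedge of trees. The
claims about $\pi_1(\Omega/\tau)$ follow from van Kampen's theorem
and~$(*)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
Choose $\Omega$ for each member of $\cala$, and let $d$ bound the number
of markings needed for any of them. Fix $r>15cd$, and let $Y$ be the
wedge of $r$ copies of each member of $\cala$. Apply
Lemma~\ref{lem:dense} to the long collar of $Y$, whose spine has six
near vertices, six near edges and no other near cells. We obtain
$V\supseteq Y^\nu$ and a spine $G$ with at most $15\nu$ cells.

The complex $V'=V\cup\Cone(G)$ is large and acyclic. By $(*)$, its
fundamental group is normally generated by at most $15c\nu$ markings
$A\to\Cone(G)$. For each of these, attach the corresponding $\Omega$ to
$V'\vee\tau V'$ along the marking and its image under $\tau$. This gives
a large acyclic $\tau$-complex $Z$ whose fixed set is a tree.

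The map $\pi_1(V')\to\pi_1(Z/\tau)$ is trivial. So $\pi_1(Z/\tau)$ is
normally generated by at most $15cd\nu<r\nu$ markings into the copies
of~$\Omega$. Assign to these markings distinct summands of $Y^\nu$ of
the appropriate kinds; a copy of $A_0$ is left over. Let $Y_1$ be the
wedge of the assigned summands and their images under $\tau$, and let
$Y_2=A_0\vee\tau A_0$ be formed from the spare copy. The markings define
an equivariant pointed map $f\colon Y_1\to Z$, whose image meets
$Y^\nu\vee\tau Y^\nu$ only in~$o$.

Let $L=\overline Z$. By Lemma~\ref{lem:close}, $L$ is large and acyclic,
and $Y_2$ is isolated in it. The set $L^\tau$ is a wedge of copies of
$Z^\tau$, so it is a tree. The group $\pi_1(L/\tau)$ is generated by the
images of the copies of $\pi_1(Z/\tau)$. Each of these is normally
generated by loops in $f(Y_1)$. Such loops are identified with loops in
the preceding copy of $V'$, and so are null-homotopic in $L/\tau$. Hence
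$L/\tau$ is simply connected.

We finish with an argument from~\cite[Section~4]{Leary}. The chain
complex $C_*(L,L^\tau)$ is a bounded exact complex of free
$\zz[\tau]$-modules, so it stays exact on passing to coinvariants. Thus
$H_*(L/\tau,L^\tau)=0$, and $L/\tau$ is contractible.
\end{proof}

\section{The main result}\label{sec:main}

Replace $X$ by its barycentric subdivision. The vertices of each simplex
are then linearly ordered, and a map that is injective on simplices
induces an order-preserving map. So it suffices to work with ordered
complexes, in which every $j$-simplex is identified with the standard
simplex $\Delta^j$.

We now allow infinite complexes. Largeness and isolation are conditions
on finitely many vertices of a complex or of a link, so they pass to
directed unions.

\begin{proof}[Proof of Theorem B]
In either case, regard the $j$-dimensional standard cell as a face of
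the $(j+1)$-dimensional one. We define large acyclic complexes $D^j$ over
the $j$-cell, together with the complexes $D_X$, by induction on
dimension. Let $D^0$ be a point. When $D_X$ has been defined for
$\dim X<j$, put
\[
\partial D^j=D_{\partial\Delta^j},\qquad D^j=\widehat{\partial D^j},
\]
where Theorem~\ref{thm:fill} is applied over the $j$-cell. For
$\dim X=j$, obtain $D_X$ from $D_{X^{(j-1)}}$ by attaching one copy of
$D^j$ along $\partial D^j$ for each $j$-simplex. For general $X$, take
the union over the skeleta. By Lemma~\ref{lem:glue}, $D_X$ is large.

Inductively choose maps $D^j\to\Delta^j$ extending the maps already
defined on $\partial D^j$. They give a natural map $D_X\to X$. Suppose
that this is a homology isomorphism for complexes of dimension less
than~$j$. Since $D^j$ is acyclic, the map
$(D^j,\partial D^j)\to(\Delta^j,\partial\Delta^j)$ is a homology
isomorphism with any constant coefficients. A local system on $X$ is
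constant on each simplex, so the five lemma gives the result in
dimension $j$. The general case follows by taking direct limits.
Finally, $D^j$ has dimension exactly $j$, because
$H_j(D^j,\partial D^j)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take the cubical complexes $D^j$ and $D_X$ for $k=5$, with $\tau$ acting
trivially. The complex $D^1$ is a tree. For each $j\ge2$, fix maps
$A_i\to D^j$ as in Theorem~\ref{thm:fill}(b). Each $A_i$ lies over a
square face of some 3-dimensional face of $[0,1]^{\max(j,3)}$. So
Proposition~\ref{prop:inv} gives $\tau$-complexes
$L_i\supseteq A_i\vee\tau A_i$.

Form $T_X$ from $D_X$ by attaching, to the copy of $D^j$ belonging to
each simplex of dimension $j\ge2$, a copy of each $L_i$ along
$A_i\vee\tau A_i\to D^j$. Then $T_X$ has flag-no-square links, and
$T_X^\tau$ is $D_X$ with some trees glued on at vertices. The claims
about finiteness, dimension, functoriality, unions and injectivity are
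immediate. If $X_0$ is a subcomplex of $X$, then $T_X$ is obtained from
$T_{X_0}$ by attachments, so $T_{X_0}$ is isolated in $T_X$.

Write $T^j=T_{\Delta^j}$ and $\partial T^j=T_{\partial\Delta^j}$. Both
$T^j$ and its fixed set are acyclic. The quotient $T^j/\tau$ is obtained
from $D^j$ by gluing on contractible complexes along acyclic ones, whose
images normally generate $\pi_1(D^j)$. So it is acyclic and simply
connected, hence contractible.

Inductively choose maps $T^j/\tau\to\Delta^j$ extending those on
$\partial T^j/\tau$. These define a natural map $t_X$ with
$t_X\tau=t_X$. Properties (1) and~(3) follow as in the proof of
Theorem~B. Property~(2) follows by induction over skeleta from the
gluing theorem for homotopy equivalences.

For (4) we use Gromov's result in the following form: a finite cube
complex with flag-no-square links is locally CAT($-1$) when its cubes
are regular hyperbolic cubes of sufficiently small edge length
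(\cite[4.2.C]{Gromov}, \cite[Proposition~I.6.8]{Davis}). Choose
$\epsilon$ small enough for this to apply, for all $j\le n$, to $T^j$
and to its double along $\partial T^j$. The double is large by
Lemma~\ref{lem:glue}. Then $\partial T^j$ is locally convex in $T^j$,
since it is the fixed set of an isometry of the double.

Suppose that $X$ is finite and $\dim X\le n$. We show by induction on the
number of simplices that $T_X$ is locally CAT($-1$), and that $T_{X_0}$
is locally convex in it for each proper subcomplex $X_0$. Choose a
maximal simplex $\sigma$ of $X$ not in $X_0$, and let $X_1$ be the
result of deleting its interior. Then $T_X$ is the union of $T_{X_1}$
and a copy of some $T^j$, glued along $\partial T^j$, which is locally
convex in both. By the gluing theorem~\cite[II.11.6]{BH}, $T_X$ is
locally CAT($-1$) and $T_{X_1}$ is locally convex in it. By induction
$T_{X_0}$ is locally convex in $T_{X_1}$.

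If $X$ is infinite, each vertex link of $T_X$ is the directed union of
the links coming from finite subcomplexes. These are CAT(1), and the
inclusions between them preserve distances less than $\pi$. So the link
is CAT(1), and the inclusion of the link coming from any subcomplex
$X_0$ preserves distances less than $\pi$. There are finitely many shapes
of cells, so the link condition~\cite[II.5.2]{BH} gives~(4), together
with the local convexity of $T_{X_0}$. For the Euclidean metric, in any
dimension, local convexity holds because the links of $T_{X_0}$ are full
subcomplexes of flag links~\cite[Appendix~B]{Leary}.

Finally, let $f\colon X\to X'$ be locally injective. Each point of $T_X$
has a neighbourhood in $T_{X_0}$, where $X_0$ is the closed star of a
vertex of the unsubdivided complex $X$. The map $f$ is injective on
$X_0$, so $T_{X_0}$ is locally convex in both $T_X$ and $T_{X'}$. Hence
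$T_f$ is a local isometry.
\end{proof}

\section{Some other properties of $T_X$}\label{sec:other}

\begin{corollary}\label{cor:groups}
Every finite connected simplicial complex $X$ has the homology of a
torsion-free hyperbolic group $G$ that is virtually compact special. In
particular $G$ is residually finite and linear over $\zz$. Moreover $X$
is homotopy equivalent to $\underline{\mathrm{E}}\Gamma/\Gamma$ for a
hyperbolic group $\Gamma$ containing $G$ with index at most two.
\end{corollary}

\begin{proof}
Let $G=\pi_1(T_X)$, and let $\Gamma$ be the group of lifts of
$\langle\tau\rangle$ to the universal cover. This cover is a CAT($-1$)
cube complex on which $\Gamma$ acts properly and cocompactly, so it is a
model for $\underline{\mathrm{E}}\Gamma$. A hyperbolic group with such an
action is virtually compact special~\cite{Agol}, and hence embeds in some
$\mathrm{SL}_m(\zz)$~\cite{HW}.
\end{proof}

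\begin{corollary}
For each $n\ge2$ there is a finite, acyclic, locally CAT($-1$) cube
complex of dimension $n$ whose fundamental group has cohomological
dimension at least $n-1$.
\end{corollary}

\begin{proof}
Take $D^n$. It contains the locally convex subcomplex $\partial D^n$,
which has the homology of $S^{n-1}$. So $\pi_1(D^n)$ has a subgroup with
non-zero homology in degree $n-1$.
\end{proof}

Since Theorem~A applies to spheres, its dimension bounds cannot be
lowered when $\dim X\ne2$. The same is true of the remaining bound.

\begin{proposition}\label{prop:sharp}
No finite cube complex $T$ of dimension at most two with flag-no-square
links admits a cubical involution $\tau$ and a map $T\to S^2$ satisfying
(2) and~(3) of Theorem~A.
\end{proposition}

\begin{proof}
Suppose that $T$ exists. The fixed set $T^\tau$ is connected and locally
convex, so it is aspherical and $\pi_1(T^\tau)$ embeds in the fundamental
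group of its component of $T$. As in Corollary~\ref{cor:groups}, it
follows that $\pi_1(T^\tau)$ is residually finite.

After subdivision, $(T/\tau,T^\tau)$ is a finite pair of dimension at
most two, and $H_*(T/\tau,T^\tau)=0$. So $\pi_1(T/\tau)$ is obtained from
$\pi_1(T^\tau)$ by adding equally many generators and relators, with an
invertible matrix of exponent sums. Gerstenhaber and Rothaus proved that
such a system of equations over a finite group has a solution in a
larger group~\cite{GR}. Applying this to the finite quotients of
$\pi_1(T^\tau)$ shows that $\pi_1(T^\tau)$ embeds in $\pi_1(T/\tau)=1$.
Hence $T^\tau$ is contractible, contradicting $H_2(T^\tau)\cong\zz$.
\end{proof}

\section{Closing remarks}\label{sec:closing}

When $X$ is infinite-dimensional, $T_X$ still has flag-no-square links
and satisfies (1)--(3) of Theorem~A. We do not claim that it has a
locally CAT($-1$) metric, since our edge length $\epsilon$ depends on the
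dimension.

The complexes constructed here are far from being manifolds, and the
method does not address the existence of aspherical homology spheres in
high dimensions. We also do not know whether the group $G$ in
Corollary~\ref{cor:groups} can always be chosen to be a duality group,
which would give a hyperbolic version of the theorems of Hausmann and
Kim.

\end{document}
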